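\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[british]{babel}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\step}[2]{\par\medskip\noindent\textit{Step #1. #2}\par\smallskip\noindent}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bd}{\mathbf d}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\pr}{\mathbb P}
\newcommand{\ex}{\mathbb E}
\newcommand{\dv}{\operatorname{\mathbf{deg}}}
\newcommand{\sm}{\setminus}

\title{A blow-up lemma for exact decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The blow-up lemma for approximate decompositions, proved by Kim, K\"uhn, Osthus and Tyomkyn and strengthened by Ehard and Joos, packs any collection of bounded degree graphs into a quasirandom multipartite graph, provided a constant proportion of the edges may stay uncovered. We remove this loss for typical host graphs. If the pairs of the host are regular, then it suffices to leave $O(n)$ edges uncovered, which is best possible. Under a condition on the degree sequences that all regular graphs satisfy, we obtain an exact decomposition whenever the necessary divisibility conditions hold.

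In particular, for every $\Delta$ and all large $n$, the complete graph $K_n$ decomposes into any collection of $n$-vertex regular graphs whose degrees are at most $\Delta$ and sum to $n-1$. This proves a conjecture of Glock, Joos, Kim, K\"uhn and Osthus.
\end{abstract}

\maketitle

\section{Introduction}

When can the edges of a dense graph be partitioned into copies of given sparse graphs? For copies of one fixed graph in a large complete graph, Wilson~\cite{Wil} showed that divisibility is the only obstruction. The question becomes harder when the given graphs may be spanning. The best known instance is the Oberwolfach problem, which asks for a decomposition of $K_n$ into copies of a given $2$-factor. Glock, Joos, Kim, K\"uhn and Osthus solved it for large $n$. They also conjectured~\cite[Conjecture~1.4]{GJKKO} that for large $n$, \emph{every} collection of $n$-vertex regular graphs of bounded degree with $\binom n2$ edges in total decomposes $K_n$.

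Approximate results of this kind are known in great generality~\cite{ABHP,EJ,EJ2,KKOT}. The exact results all use some particular structure in the given graphs. In~\cite{GJKKO}, linearly many of the graphs are copies of one $2$-factor and the others are separable. Keevash and Staden~\cite{KS} proved the conjecture for $2$-regular graphs, and Kang, Methuku and Oviedo~\cite{KMO} recently extended this to regular hosts of large degree. Ehard and Joos~\cite{EJ} proved it when linearly many of the graphs have linearly many components of bounded size. The perfect packing results in~\cite{ABCHPT,ABCT,JKKO} rely on leaves or bare paths. To our knowledge, no earlier result applies to a collection of cubic expanders.

In this paper we prove the conjecture. We deduce it from an exact version of the main tool for approximate decompositions.

\subsection{The blow-up lemma for approximate decompositions}

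Let $R$ be a graph on $[r]$, possibly with loops. An \emph{$R$-graph} is a simple graph whose vertex set is partitioned into $r$ \emph{clusters} of size $n$, such that an edge joins the $i$th to the $j$th cluster only if $ij\in E(R)$. A \emph{blow-up instance} $(\cH,G,R)$ consists of an $R$-graph $G$ with clusters $V_1,\dots,V_r$ and a collection $\cH$ of $R$-graphs $H$ with clusters $X_1^H,\dots,X_r^H$. It is \emph{$\Delta$-bounded} if $r\le\Delta$ and $\Delta(H)\le\Delta$ for all $H\in\cH$. We write $e_{ij}(G)$ for the number of edges of $G[V_i,V_j]$, where $G[V_i,V_i]:=G[V_i]$, and we put $e_{ij}(\cH):=\sum_{H\in\cH}e_{ij}(H)$.

A \emph{placement} of $H$ is a bijection $V(H)\to V(G)$ that maps each $X_i^H$ onto $V_i$. A \emph{packing} of $\cH$ into $G$ is a choice of placements that maps the edges of all $H\in\cH$ to distinct edges of $G$. It is a \emph{decomposition} if every edge of $G$ is used. The non-partite setting is the case where $R$ is a single loop.

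Kim, K\"uhn, Osthus and Tyomkyn~\cite{KKOT} extended the blow-up lemma of Koml\'os, S\'ark\"ozy and Szemer\'edi~\cite{KSS} to packings. They showed that a bounded blow-up instance with super-regular pairs has a packing if
\begin{equation}\label{eq:old}
e_{ij}(\cH)\le(1-\alpha)\,e_{ij}(G)\qquad\text{for all }ij\in E(R),
\end{equation}
where $\alpha>0$ is fixed. The main theorem of Ehard and Joos~\cite{EJ} gives, under the same condition, a packing with additional quasirandom properties. In~\cite{EJ2} they extended this to sparse typical hypergraphs, again with a loss of the form~\eqref{eq:old}.

Super-regularity alone does not allow one to improve on~\eqref{eq:old}. Let $R$ be a triangle, and let $A\subseteq V_1$ and $B\subseteq V_2$ be very small sets of linear size. Take the three pairs to be $n/2$-regular and random, subject to $A$ being joined to one half of $V_3$ and $B$ to the other half. The pairs are super-regular, but the $\Omega(n^2)$ edges between $A$ and $B$ lie in no triangle. So triangle factors cannot cover them.

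We therefore use typicality, as do~\cite{EJ2,Kee2,KS}. Let $N_G(S)$ denote the \emph{common} neighbourhood of $S$. Given densities $\bd=(d_{ij})_{ij\in E(R)}$, a set $W\subseteq V_i$ is \emph{$(\eps,s,\bd)$-typical} in $G$ if
\[
|W\cap N_G(S)|=d_i(S)|W|\pm\eps n,\qquad\text{where } d_i(S):=\prod_{j:\,ij\in E(R)}d_{ij}^{|S\cap V_j|},
\]
for every set $S\subseteq\bigcup_{j:\,ij\in E(R)}V_j$ with $|S|\le s$. The graph $G$ is \emph{$(\eps,s,\bd)$-typical} if all its clusters are. We compare vectors coordinatewise and identify numbers with constant vectors.

\subsection{Main results}

Our first theorem reduces the quadratic loss in~\eqref{eq:old} to a linear one. It makes no assumption on $\cH$ apart from bounded degree.

\begin{theorem}\label{thm:linear}
For all $\alpha>0$ there exist $\eps>0$ and $s,C,n_0\in\mathbb N$ such that the following holds for all $n\ge n_0$ and $\bd\ge\alpha$. Suppose $(\cH,G,R)$ is an $\alpha^{-1}$-bounded blow-up instance and $G$ is $(\eps,s,\bd)$-typical. Suppose that for all $ij\in E(R)$ the graph $G[V_i,V_j]$ is regular and
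\[
e_{ij}(\cH)\le e_{ij}(G)-Cn.
\]
Then $\cH$ packs into $G$.
\end{theorem}

This is best possible up to the value of $C$: if $n$ is even, then every packing of cycles into $K_n$ misses at least $n/2$ edges.

To cover all edges we have to take divisibility into account. The \emph{degree vector} $\dv(x)\in\bZ^r$ of a vertex $x$ lists its numbers of neighbours in the $r$ clusters. Let $\Lambda_i\subseteq\bZ^r$ be the lattice generated by all differences $\dv(x)-\dv(y)$ with $x,y\in X_i^H$ and $H\in\cH$. If $G$ has a decomposition into $\cH$, then
\begin{equation}\label{eq:div}
\dv_G(v)-\sum_{H\in\cH}\dv(x_H)\in\Lambda_i\qquad\text{for all }i\in[r]\text{ and }v\in V_i.
\end{equation}
Here $x_H\in X_i^H$ is arbitrary, and its choice does not matter. A vector $\mathbf w$ is \emph{$\alpha$-popular} for $i$ if for at least $\alpha n$ graphs $H\in\cH$, the cluster $X_i^H$ contains $\alpha n$ disjoint pairs $x,y$ with $\dv(x)-\dv(y)=\mathbf w$.

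\begin{theorem}\label{thm:exact}
For all $\alpha>0$ there exist $\eps>0$ and $s,n_0\in\mathbb N$ such that the following holds for all $n\ge n_0$ and $\bd\ge\alpha$. Suppose $(\cH,G,R)$ is an $\alpha^{-1}$-bounded blow-up instance with $|\cH|\le\alpha^{-1}n$, and $G$ is $(\eps,s,\bd)$-typical. Suppose that each $\Lambda_i$ is generated by the vectors that are $\alpha$-popular for $i$. Then $G$ has a decomposition into $\cH$ if and only if $e_{ij}(\cH)=e_{ij}(G)$ for all $ij\in E(R)$ and~\eqref{eq:div} holds.
\end{theorem}

If all graphs $H[X_i^H,X_j^H]$ are regular, then $\Lambda_i=\{0\}$ and the popularity assumption holds trivially. In general it cannot be omitted. For odd $n$, take two single edges, one cycle of length $n-2$ and $(n-3)/2$ cycles of length $n$. These graphs have $\binom n2$ edges, and they can be placed so that the degrees sum to $n-1$ at every vertex. Yet they do not decompose $K_n$, because two distinct edges do not form a graph with even degrees.

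Our theorems do not subsume~\cite{EJ}. That paper needs only super-regularity, allows $r$ to be large in terms of $\eps$, and provides set and vertex testers, which we do not track.

\subsection{Applications}

Theorem~\ref{thm:exact} yields the conjecture of Glock, Joos, Kim, K\"uhn and Osthus, even for typical hosts. In other words, the assumption on small components in~\cite[Theorem~1.4]{EJ} can be dropped.

\begin{theorem}\label{thm:regular}
For all $\alpha>0$ there exist $\eps>0$ and $s,n_0\in\mathbb N$ such that the following holds for all $n\ge n_0$ and $d\ge\alpha$. Suppose $G$ is a regular $(\eps,s,d)$-typical graph on $n$ vertices. Suppose $\cH$ is a collection of regular graphs on $n$ vertices, each of degree at most $\alpha^{-1}$, with $\sum_{H\in\cH}e(H)=e(G)$. Then $G$ has a decomposition into $\cH$.
\end{theorem}

We record two more consequences for complete graphs. For $k=2$, the second one contains Alspach's conjecture on cycle decompositions for large odd $n$; that conjecture was proved by Bryant, Horsley and Pettersson~\cite{BHP}.

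\begin{theorem}\label{thm:complete}
For every $k\in\mathbb N$ there is a constant $C$ such that the following holds for all large $n$ and every collection $\cH$ of graphs with at most $n$ vertices each.
\begin{enumerate}[label=\rm(\roman*)]
\item If $\Delta(H)\le k$ for all $H\in\cH$ and $\sum_{H\in\cH}e(H)\le\binom n2-Cn$, then $\cH$ packs into $K_n$.
\item If all $H\in\cH$ are $k$-regular, then $K_n$ has a decomposition into $\cH$ if and only if $k$ divides $n-1$ and $\sum_{H\in\cH}e(H)=\binom n2$.
\end{enumerate}
\end{theorem}

\section{Proof sketch}

The exact results in~\cite{ABCHPT,EJ,GJKKO,KS} leave some small pieces of the given graphs unembedded and then insert them using Keevash's work on designs~\cite{Kee2}. An expander has no suitable pieces. We instead embed every graph completely and correct the packing afterwards. Apart from classical tools, the proof is self-contained.

Our outline follows the refined absorption method of Delcourt and Postle~\cite{DP}. We set aside a sparse reserve graph $Z$. We then build one absorber that can take in every subgraph of $Z$ with a given degree sequence, and we cover all edges outside $Z$ and the absorber.

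The absorber rests on the following observation. We can overlay $k$ of the given graphs so that $k$ host vertices have the same neighbourhood, except for one private neighbour each. Permuting these $k$ vertices simultaneously in all $k$ graphs changes only the $k$ private edges. So this gadget can cover any perfect matching between two fixed $k$-sets. We connect $o(n^2)$ gadgets along a network built from flows in expanders. The passage from a signed solution to an actual one is in the spirit of Keevash~\cite{Kee3}.

The absorber is necessarily larger than $Z$. Removing it therefore spoils the typicality of the host by more than we can afford, and the known approximate results do not apply. We prove an approximate packing lemma that tolerates such a perturbation. It embeds one graph at a time, class by class as in R\"odl and Ruci\'nski~\cite{RR}, using a local rule whose errors are repaired by exchanges as in Sauer and Spencer~\cite{SS}. Slightly biased exchanges then make all edges almost equally likely to be used. This step is a form of regularity boosting~\cite{GKLO}, and Fan and Lu~\cite{FL} use biased exchanges for a similar purpose for tight cycles. As in many nibble arguments, we add random deletions to stop the errors from accumulating.

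For irregular graphs we must also control how often each host vertex receives each degree vector. We achieve this up to an additive constant by an induction on the number of rare degree vectors.

\section{Preliminaries}

\subsection{Notation}
We write $a\ll b$ if $a>0$ is sufficiently small in terms of $b$, and we ignore roundings that do not affect the argument. An event holds \emph{with high probability} if it fails with probability $n^{-\omega(1)}$. We assume throughout that $R$ has an edge. We identify a graph with the indicator vector of its edge set, so graphs can be added and subtracted. For an $R$-graph $H$ with clusters $X_i$, let
\[
\rho_{ij}(H):=n^{-2}\sum_{x\in X_i}|N_H(x)\cap X_j|,\qquad \rho(H):=(\rho_{ij}(H))_{ij\in E(R)},\qquad \rho(\cH):=\sum_{H\in\cH}\rho(H).
\]
A pair of vertices is \emph{admissible} if the indices of their clusters are adjacent in $R$. A vertex set is \emph{full} if all its admissible pairs are edges.

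\subsection{Probabilistic tools and typical graphs}
We use Chernoff's inequality, also for hypergeometric variables, and Azuma's inequality; see~\cite{McD}. The latter has the following standard consequence. Let $Y$ be a function of independent uniformly random permutations of $N$ points in total, and suppose a transposition changes $Y$ by at most $b$. Then
\begin{equation}\label{eq:perm}
\pr[|Y-\ex Y|\ge t]\le2\exp\big(-t^2/(2b^2N)\big).
\end{equation}

Let $G$ be $(\eps,s,\bd)$-typical. Adding or deleting an $R$-graph of maximum degree at most $\zeta n$ increases $\eps$ by at most $s\zeta$. If $\bd^1+\dots+\bd^k=\bd$ and $n$ is large, then a random partition splits $G$ into $(2\eps,s,\bd^a)$-typical graphs, $a\in[k]$, which we call \emph{slices}. Typicality persists when $s$ is decreased, and we often apply a lemma with a smaller value of $s$ than the one at hand.

\begin{fact}\label{fact:greedy}
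Suppose $1/n\ll\eps,\lambda\ll\lambda'\ll\theta,1/K,1/r$, and $G$ is $(\eps,2K,\bd)$-typical with $\bd\ge\theta$. Suppose we are given a list of non-empty vertex sets of size at most $K$, with no vertex in more than $\lambda n$ of them. Then each set can be extended by up to $K$ new vertices in prescribed clusters so that the following holds. All admissible pairs in an extended set that contain a new vertex are edges of $G$, and we call them \emph{reserved}. No edge is reserved twice, and no vertex lies in more than $\lambda'n$ extended sets.
\end{fact}

\begin{proof}
Choose the new vertices one at a time. Avoid the at most $Kr\sqrt\lambda n$ vertices that have already been chosen $\sqrt\lambda n$ times. Every vertex is then incident to at most $4K\sqrt\lambda n$ reserved edges. As typicality provides $\theta^{2K}n/2$ candidates, a choice always exists.
\end{proof}

\begin{fact}\label{fact:factor}
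Suppose $1/n\ll\eps\ll\theta,1/K$, the graph $G$ is $(\eps,2,\bd)$-typical with $\bd\ge\theta$, and $ij\in E(R)$. Let $f\colon V_i\cup V_j\to[K]$ have the same sum on $V_i$ and on $V_j$, and suppose this sum is even if $i=j$. Then $G[V_i,V_j]$ has a spanning subgraph with degree function $f$.
\end{fact}

\begin{proof}
Let $J$ be a largest subgraph with degrees at most $f$, and suppose $J$ is not as required. Then some $u\in V_i$ and $v\in V_j$ have too small a degree, where $u=v$ only if the deficit is at least~$2$. By maximality, all neighbours of $u$ and of $v$ in $G[V_i,V_j]-J$ have positive degree in $J$. So $J-\{u,v\}$ contains a matching that consists of $\theta n/(20K)$ edges $ww'$ with $uw\in G[V_i,V_j]-J$ and as many edges $zz'$ with $vz\in G[V_i,V_j]-J$. By Cauchy--Schwarz, any sets $A\subseteq V_i$ and $B\subseteq V_j$ contain $d_{ij}|A||B|\pm O(\sqrt\eps n^2)$ adjacent pairs. Hence $w'z'\in G-J$ for some choice of the two edges. Replacing $ww',zz'$ by $uw,w'z',zv$ gives a contradiction.
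\end{proof}

\subsection{Types, pinnings and profiles}
From now on every vertex of every $H\in\cH$ has a \emph{type} $t$, which determines the index $i(t)$ of its cluster. Let $n_t(H)$ be the number of vertices of type $t$ in $H$, and let $N_t:=\sum_{H\in\cH}n_t(H)$. The collection is \emph{$\theta$-tame} if $|\cH|\le n/\theta$, and $r$, all degrees and the number of types are at most $1/\theta$.

A \emph{pinning} $\phi_0$ of $H$ is the restriction of a placement to a set $P=P_H$ of \emph{pinned} vertices. Edges that do not lie inside $P$ are \emph{free}. Let $T$ be a set of types. We call $\phi_0$ an \emph{$(\eps,\theta,T)$-pinning} if $|P|\le\eps n$, every unpinned vertex has its type in $T$, and every type in $T$ occurs on at least $\theta n$ unpinned vertices. An $(\eps,\theta,T)$-pinning of $\cH$ consists of one for each member. Its \emph{load} is the largest number of pinned vertices mapped to one vertex of $G$. An \emph{extension} of $\phi_0$ in $G$ is a choice of placements that agree with $\phi_0$ and map all free edges to distinct edges of $G$.

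We call $T$ \emph{faithful} if both of the following hold. Vertices of the same type $t$, whether in $T$ or not, have the same degree vector $\dv(t)$. Whenever $ij\in E(R)$, some $t\in T$ with $i(t)=i$ has a positive $j$th coordinate in $\dv(t)$.

A \emph{profile} $c$ consists of an integer $c_t(v)$ for each type $t$ and each $v\in V_{i(t)}$. The profile of a choice of placements counts the vertices of type $t$ that are mapped to $v$. A profile is \emph{$k$-balanced} if $c_t(v)=N_t/n\pm k$ for all $t$ and $v$. It is \emph{feasible} for an $(\eps,\theta,T)$-pinning if
\[
\sum_vc_t(v)=N_t\ \text{ for all }t,\qquad \sum_tc_t(v)=|\cH|\ \text{ for all }v,
\]
and for $t\notin T$ the values $c_t(v)$ are those given by the pinning.

\begin{fact}\label{fact:round}
Suppose a $\theta$-tame collection has an $(\eps,\theta',T)$-pinning with $\eps<1$ whose counts for the types outside $T$ are $k$-balanced. Then there is a feasible $(k/\theta+1)$-balanced profile.
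\end{fact}

\begin{proof}
Fix $i$. For $v\in V_i$ let $m(v):=|\cH|-\sum_{t\notin T}c_t(v)$, and let $N:=\sum_{v\in V_i}m(v)$. The matrix with entries $m(v)N_t/N$, for $v\in V_i$ and $t\in T$ with $i(t)=i$, has the required integer row and column sums. By the integrality of flows, its entries can be rounded without changing these sums.
\end{proof}

\section{Approximate packings}

\subsection{Embedding one graph}

\begin{lemma}\label{lem:embed}
Suppose $1/n\ll\eps\ll1/s\ll\delta,\theta$, and $G$ is $(\eps,s,\bd)$-typical with $\bd\ge\theta$. Let $H$ be a $\theta$-tame graph with an $(\eps,\theta,T)$-pinning $\phi_0\colon P\to U$. Let $Y_t$ be the set of unpinned vertices of type $t\in T$.
\begin{enumerate}[label=\rm(\alph*)]
\item Suppose $V(G)\sm U$ is partitioned into $(\eps,s,\bd)$-typical sets $W_t\subseteq V_{i(t)}$ with $|W_t|=|Y_t|$. Then $\phi_0$ has an extension $\phi$ in $G$ with $\phi(Y_t)=W_t$ for all $t\in T$.
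\item There are a set $P^+\supseteq P$ with $|P^+|\le\sqrt\eps n$ and a random extension $\phi$ in $G$ such that
\begin{enumerate}[label=\rm(E\arabic*)]
\item $\pr[v\in\phi(Y_t)]=|Y_t|/|V_{i(t)}\sm U|\pm1/n$ for all $t\in T$ and $v\in V_{i(t)}\sm U$;
\item $\pr[uv\in\phi(H')]=\rho_{ij}(H')/d_{ij}\pm\delta/n$ for all spanning subgraphs $H'\subseteq H$ and all edges $uv$ of $G[V_i,V_j]-U$;
\item distinct vertices $u,v$, not both in $U$, have distance at most $2$ in $\phi(H)$ with probability at most $s/n$;
\item $\pr[\phi|_Q=f]\ge n^{-|Q|}/2$ for every full set $Q\subseteq V(H)\sm P^+$ with $|Q|\le1/\theta$ and every embedding $f$ of $H[Q]$ into $G-U$ that respects the clusters.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta:=\lfloor1/\theta\rfloor$, $q:=\Delta^2+1$ and $c:=\theta^{2\Delta+1}/4$, and choose $m$ with $1/s\ll1/m\ll\delta,\theta$. Let $\sigma$ be a uniformly random placement that agrees with $\phi_0$. In case~(a) we also require $\sigma(Y_t)=W_t$ for all $t$.

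\step{1}{A local rule}
Colour the unpinned vertices with colours $1,\dots,q$ so that vertices at distance at most~$2$ get different colours and each $Y_t$ has at least $m$ vertices of each colour. To do so, first colour $qm$ vertices of each $Y_t$, all far apart, and then continue greedily. Partition the unpinned vertices into \emph{blocks}, each of one type and one colour and of size between $m$ and $2m$. Pinned vertices get colour $0$.

We define a permutation $\pi$ of $V(H)$ that fixes $P$ pointwise and preserves each block. We treat the blocks in order of colour. For a block $B$, we seek $\pi|_B$ such that $\sigma(\pi(x))\sigma(\pi(y))\in E(G)$ for all $x\in B$ and all neighbours $y$ of $x$ of smaller colour. We take the first such permutation in some fixed order. If there is none, we take the identity and say that $B$ and its vertices \emph{fail}. Put $\phi_1:=\sigma\circ\pi$. Then $\phi_1$ maps every free edge without a failed end to an edge of $G$.

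Let $\widehat H$ arise from $H$ by turning each block into a clique. The \emph{ball} of $x$ is the set of vertices within distance $4q$ of $x$ in $\widehat H$. Its size is at most some $K=K(m,\theta)$. Let $P^+$ consist of the vertices whose ball meets $P$. By induction on the colour, the outcome on the block of $x$ depends only on the indicators of the events $\sigma(a)\sigma(b)\in E(G)$, for admissible pairs $ab$ within distance $2q+1$ of $x$ in $\widehat H$.

\step{2}{Comparison with independent edges}
Let $A\subseteq V(H)\sm P$ and $S\subseteq V(G)$ have size at most $s/2$. Consider the indicators of $\sigma(a)\sigma(b)\in E(G)$ and of $\sigma(a)w\in E(G)$, over all admissible pairs with $a,b\in A$ and $w\in S$. Their joint distribution is within total variation distance $\sqrt\eps$ of that of independent Bernoulli variables with the corresponding means $d_{ij}$. To see this, reveal $\sigma$ on $A$ one vertex at a time. By typicality and inclusion--exclusion, each adjacency pattern to $S$ and the earlier images has the right probability up to an error of $2^{s+2}\eps/\theta$. The same argument shows that if $S=\emptyset$ and we condition on $\sigma|_{A_0}$ for some $A_0\subseteq A$, then the statement holds for the pairs that do not lie inside $A_0$.

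Write $\pr^*$ for probabilities when the rule of Step~1 is run on independent Bernoulli variables. In this model, $\pi|_B$ is a perfect matching in a bipartite graph on two copies of $B$. The variables that define this graph have not been inspected before, and the vertices of $B$ have disjoint neighbourhoods. So its edges appear independently, each with probability at least $\theta^\Delta$. As $m$ is large, $\pr^*[B\text{ fails}]\le m^{-3}$.

Call $\sigma$ \emph{good} if at most $n/m$ vertices fail and the following holds. For all $t\in T$, all $u\in V_{i(t)}$ and all sets $S$ of at most $\Delta$ vertices from clusters adjacent to $i(t)$, at least $cn$ vertices $y\in Y_t$ satisfy
\begin{equation}\label{eq:partner}
\phi_1(y)\in N_G(S)\qquad\text{and}\qquad\phi_1(N_H(y))\subseteq N_G(u).
\end{equation}
By the comparison above, a vertex $y\notin P^+$ fails with probability at most $m^{-3}+\sqrt\eps$. If $y\in Y_t\sm P^+$, it satisfies~\eqref{eq:partner} with probability at least $\theta^{2\Delta}-\sqrt\eps$, because in the independent model $\pi$ does not depend on the variables that involve $S\cup\{u\}$. A transposition in $\sigma$ changes each of our counts by at most $2K$. So by~\eqref{eq:perm}, $\sigma$ is good with probability at least $1-e^{-\sqrt n}$. We condition on this event, which changes all probabilities by a negligible amount.

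\step{3}{Repairing the failed vertices}
Start with $\phi:=\phi_1$ and treat the failed vertices $x$ in turn. Say $x\in Y_t$, and put $u:=\phi(x)$ and $S:=\phi(N_H(x))$. Consider the vertices $y\in Y_t$ that satisfy~\eqref{eq:partner} and have distance at least $3$ from all failed vertices and all earlier partners. There are at least $cn/2$ of them. Choose one uniformly at random as the \emph{partner} of $x$, and exchange the images of $x$ and $y$.

Now all edges at $x$ and $y$ are mapped to edges of $G$, and no other edge has moved. So in the end $\phi$ is an extension in $G$ with $\phi(Y_t)=\sigma(Y_t)$. This proves~(a) and~(E1).

\step{4}{The distribution in case {\rm(b)}}
Let $Q$ and $f$ be as in~(E4), and let $d(Q)$ be the product of the densities that correspond to the edges of $H[Q]$. Let $g$ range over the injections that map each $x\in Q$ into its own block. Let $\mathcal E_g$ be the event that $\pi|_Q=g$ and no vertex of $Q$ fails. We have $\pr[\sigma\circ g=f]=(1\pm\sqrt\eps)n^{-|Q|}$. As $Q$ is full, the event $\sigma\circ g=f$ forces all indicators inside $g(Q)$ to be $1$, and so does $\mathcal E_g$. Step~2 therefore gives $\pr[\mathcal E_g\mid\sigma\circ g=f]=\pr^*[\mathcal E_g]/d(Q)\pm\sqrt\eps$. Summing over $g$, we obtain
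\begin{equation}\label{eq:local}
\pr[\phi_1|_Q=f\text{ and no vertex of $Q$ fails}]=(1\pm1/m)\,n^{-|Q|}/d(Q).
\end{equation}
Given $\sigma$, any fixed vertex becomes a partner with probability at most $2/(cm)$. This yields~(E4).

Next let $u\notin U$. Then $a:=\sigma^{-1}(u)$ lies in $P^+$ with probability at most $2\sqrt\eps$. Condition on $a\notin P^+$ and apply Step~2 to the at most $2mq$ blocks within distance $2$ of the block of $a$. We find that $\phi_1^{-1}(u)$ is within distance $2$ of a failed vertex with probability at most $1/m$.

Say that $u$ and $v$ are \emph{involved} in the exchange of $x$ and $y$ if, just before it, the preimage of one of them is within distance $2$ of $x$ and that of the other is within distance $2$ of $y$. Each vertex of $G$ changes its preimage at most once. So there are at most $2q$ steps in which the preimage of $u$ is within distance $2$ of $x$. If $u\notin U$, then the probability that there is such a step at all is at most $4/(cm)$. In each such step, $y$ is within distance $2$ of the preimage of $v$ with probability at most $2q/(cn)$. Hence $u$ and $v$ are involved in some exchange with probability at most $8q^2/(cn)$. If $u,v\notin U$, this probability is at most $32q^2/(c^2mn)$.

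If $u$ and $v$ have distance at most $2$ in $\phi(H)$, then either they were involved in an exchange or neither preimage has changed. In the latter case, $\sigma^{-1}(u)$ lies in the ball of $\sigma^{-1}(v)$, which has probability at most $2K/n$. This proves~(E3).

Finally, let $uv$ be as in~(E2). There are $\rho_{ij}(H')n^2$ pairs $(x,y)\in X_i^H\times X_j^H$ with $xy\in E(H')$. Consider the probability that $\phi_1$ maps $(x,y)$ to $(u,v)$ and neither $x$ nor $y$ is moved in Step~3. If $x,y\notin P^+$, it is $(1\pm m^{-1/2})/(d_{ij}n^2)$ by~\eqref{eq:local}. For each of the other at most $2\Delta\sqrt\eps n$ pairs, it is at most $8m^2/n^2$. Adding the probability that $u$ and $v$ are involved in an exchange gives~(E2).
\end{proof}

\subsection{Prescribing the profile}

For a small collection we can prescribe the profile exactly.

\begin{lemma}\label{lem:small}
Suppose $1/n\ll\eps\ll1/s\ll\theta$, and $G$ is $(\eps,s,\bd)$-typical with $\bd\ge\theta$. Let $\cH$ be a $\theta$-tame collection of $m$ graphs, where $1/\eps\le m\le\eps n$, with an $(\eps,\theta,T)$-pinning of load at most $\eps m$. Then every feasible $\eps m$-balanced profile $c$ is the profile of an extension in $G$.
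\end{lemma}

\begin{proof}
Complete the pinning of each $H$ to a uniformly random placement, independently. Let $W_t^H$ be the image of the unpinned vertices of type $t\in T$, and let $c'$ be the resulting profile. Each $c'_t(v)$ has mean $N_t/n\pm3\eps m$ and variance at most $m\le\eps m^2$. By Markov's and Chernoff's inequalities, we can fix an outcome with the following properties:
\begin{itemize}
\item $\sum_{t,v}|c'_t(v)-c_t(v)|\le\eps^{1/3}mn$;
\item all sets $W_t^H$ are $(4\eps,s,\bd)$-typical;
\item any two such sets from the same cluster and different graphs share at least $\theta^2n/2$ vertices.
\end{itemize}

While $c'\ne c$, we modify the sets as follows. By feasibility, there are $t,t'\in T$ and vertices $u,v$ with
\[
c'_t(u)>c_t(u),\qquad c'_t(v)<c_t(v),\qquad c'_{t'}(v)>c_{t'}(v).
\]
Then $u\in W_t^H$ for at least $\theta m/2$ graphs $H$, and $v\in W_{t'}^{H'}$ for at least $\theta m/2$ graphs $H'$. Choose distinct such $H$ and $H'$ that have each been modified fewer than $\eps^{1/6}n$ times, and choose $w\in W_{t'}^H\cap W_t^{H'}$. Exchange $u$ and $w$ between $W_t^H$ and $W_{t'}^H$. Exchange $v$ and $w$ between $W_{t'}^{H'}$ and $W_t^{H'}$.

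The counts at $w$ do not change, and $\sum|c'-c|$ drops by at least $2$. So there are at most $\eps^{1/3}mn$ steps. At most $2\eps^{1/6}m$ graphs are ever excluded, and the required choices always exist.

In the end $c'=c$. All sets $W_t^H$ are $(\eps^{1/7},s,\bd)$-typical, even after a graph of maximum degree at most $m/\theta$ has been deleted from $G$. We now embed the graphs one by one using Lemma~\ref{lem:embed}(a), deleting the used edges each time.
\end{proof}

\subsection{Covering a matching}

The next lemma embeds a graph so that it covers a given random matching. The matching may have size $\mu n$, yet the edges of $G$ are used evenly up to an error $\xi$ that is much smaller than $\mu$.

\begin{lemma}\label{lem:boost}
Suppose $1/n\ll\eps\ll1/s\ll\xi\ll\mu\ll\theta$. Let $G$, $H$ and $\phi_0\colon P\to U$ be as in Lemma~\ref{lem:embed}, with $T$ faithful, and let $i_0j_0\in E(R)$. Let $M$ be a random matching between $V_{i_0}$ and $V_{j_0}$ that is always edge-disjoint from $G$ and always satisfies $\rho_{i_0j_0}(M)=(\mu\pm\eps)/n$. Suppose $M$ covers each vertex of $V_{i_0}\cup V_{j_0}$ with probability $\mu\pm\eps$, and contains each pair with probability at most $1/(\xi n)$. Put $\mu_{ij}:=\mu$ if $ij=i_0j_0$, and $\mu_{ij}:=0$ otherwise.

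Then there is a random extension $\phi$ of $\phi_0$ in $G\cup M$ such that the graph $J$ of edges of $G$ used by free edges satisfies the following.
\begin{enumerate}[label=\rm(U\arabic*)]
\item $\pr[uv\in J]\le(\rho_{ij}(H)-\mu_{ij}/n)/d_{ij}+\xi/n$ for all edges $uv$ of $G[V_i,V_j]-U$.
\item Distinct vertices, not both in $U$, have distance at most $2$ in $J$ with probability at most $s/n$.
\item $\pr[\phi^{-1}(v)\text{ has type }t]=n_t(H)/n\pm\xi$ for all types $t$ and all $v\in V_{i(t)}\sm U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\mu\ll1/s_0\ll\delta\ll\theta_1\ll\theta$. Implicit constants depend only on $\theta$.

\step{1}{A first embedding}
As $T$ is faithful, we can greedily choose $2\mu n$ edges $x_ay_a$ of $H$ between the clusters $i_0$ and $j_0$, where all $x_a$ have the same type and all $y_a$ have the same type. We choose them at distance at least $3$ from each other and from $P$.

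For each $ij\in E(R)$, fix a type $t_{ij}\in T$ in cluster $i$ that has a neighbour in cluster $j$. Choose $\theta_1n$ pairs $(x,y)$ of vertices of this type, and call them \emph{twins}. We choose all these vertices at distance at least $3$ from each other, from $P$ and from the edges $x_ay_a$. Let $H^+$ arise from $H$ by making the set $N_H[x]\cup N_H[y]$ full for all twins $(x,y)$.

Let $M'$ consist of the edges of $M$ that avoid $U$. Pin $|M'|$ of the edges $x_ay_a$ onto $M'$, orienting them at random if $i_0=j_0$. Given this, let $\phi$ be the random embedding of $H^+$ from Lemma~\ref{lem:embed}(b), applied with $5\mu,s_0,\delta,\theta_1$ in place of $\eps,s,\delta,\theta$. Two vertices of $U\cup V(M')$, not both in $U$, can have distance at most $2$ in $\phi(H^+)$ only if they form an edge of $M'$. So~(E3) shows that~(U2) holds, even for $\phi(H^+)$.

For every type $t$ there is a number $\pi_t$ with two properties. First, $(\pi_t\pm O(\eps))n$ vertices of type $t$ are pinned onto $M'$. Second, each $v\in V_{i(t)}\sm U$ receives such a vertex with probability $\pi_t\pm O(\eps/\xi)$. Together with~(E1), this gives~(U3) with error $\sqrt\eps$ in place of $\xi$.

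For an edge $uv$ of $G[V_i,V_j]-U$, let
\[
E(uv):=\pr[uv\in J]-(\rho_{ij}(H)-\mu_{ij}/n)/d_{ij}.
\]
The matching meets $\{u,v\}$ with probability at most $3\mu$. So~(E2) and~(E3) imply $|E(uv)|\le3\delta/n$. Since types determine degree vectors, a vertex $u\in V_i\sm U$ has on average $n\rho_{ij}(H)\pm O(\sqrt\eps)$ neighbours in $V_j$ in the graph $\phi(H)$. Of these, on average $\mu_{ij}\pm\sqrt\eps$ are neighbours in $M'$, and at most $\eps s$ lie in $U$. Therefore
\begin{equation}\label{eq:margin}
\sum_{v\in N_G(u)\cap V_j\sm U}E(uv)=O(\sqrt\eps).
\end{equation}
The same holds with $i$ and $j$ interchanged. It remains to cancel $E$.

\step{2}{Writing $E$ in terms of $6$-cycles}
Fix $ij\in E(R)$ and write $d:=d_{ij}$. Regard each $6$-cycle $D$ of $G[V_i,V_j]-U$ as a vector with alternating entries $\pm1$, and put
\[
E':=\frac1{d^5n^4}\sum_D\langle E,D\rangle D.
\]
For an edge $v_0v_1$ we have
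\[
E'(v_0v_1)=\frac1{d^5n^4}\sum_{v_2,\dots,v_5}\ \sum_{k=0}^5(-1)^kE(v_kv_{k+1}),
\]
where the outer sum is over all cycles $v_0\dots v_5$, and $v_6:=v_0$. For $2\le\ell\le5$, typicality gives $(1\pm O(\eps))d^\ell n^{\ell-1}$ paths of length $\ell$ between two given vertices on suitable sides, even if a bounded set must be avoided. So the terms with $k=0$ contribute $(1\pm O(\eps))E(v_0v_1)$.

For $k\in\{1,2,3\}$, fix $v_0,\dots,v_k$. For all but $O(1)$ choices of $v_{k+1}$, the cycle has $(1\pm O(\eps))d^{5-k}n^{4-k}$ completions. By~\eqref{eq:margin}, these terms contribute $O(\sqrt\eps/n)$ in total. The cases $k=4,5$ are symmetric. Thus $|E-E'|\le\xi/n$ on $G[V_i,V_j]-U$. Choosing the sign of each $D$ suitably, we have $-E'=\sum_D\lambda_DD$ with $0\le\lambda_D=O(\delta n^{-5})$.

\step{3}{Biased exchanges}
Say the neighbours of a vertex of type $t_{ij}$ lie in the clusters $j_1,\dots,j_k$, listed with multiplicity, where $j_1=j$. For all twins of this type, order both neighbourhoods accordingly. A \emph{configuration} is a tuple $\kappa=(u,u',\mathbf a,\mathbf b)$ of $2k+2$ distinct vertices that form a full set in $G-U$, where $u,u'\in V_i$ and $a_g,b_g\in V_{j_g}$ for $g\in[k]$.

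Suppose $\phi$ maps $(x,y,N_H(x),N_H(y))$ to $\kappa$ for some twins $(x,y)$. Exchanging the images of $x$ and $y$ then adds
\[
\partial\kappa:=\sum_{g\in[k]}(u'-u)(a_g-b_g)
\]
to $J$, where products are expanded formally into edges. Let $w(\kappa)$ be the expected number of twins chosen for $ij$ that are mapped to $\kappa$. The matching $M$ avoids $\kappa$ with probability at least $1/2$, and at least half of these twins have closed neighbourhoods that avoid $P^+$. So~(E4) gives $w(\kappa)\ge\theta_1n^{-2k-1}/8$.

Write a signed $6$-cycle as $D=\sum_{l\in\bZ_3}u_l(p_l-p_{l-1})$ with $u_l\in V_i$ and $p_l\in V_j$. Choose $2k$ further vertices $u\in V_i$, $\mathbf z=(z_2,\dots,z_k)$ and $\mathbf b=(b_1,\dots,b_k)$ outside $U$, with $z_g,b_g\in V_{j_g}$. We require that they are joined to each other and to $V(D)$ in all admissible pairs. There are $\Omega(n^{2k})$ choices, and for each of them
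\[
D=\sum_{l}(u_l-u)(p_l-p_{l-1})=\sum_l\Big(\partial\big(u,u_l,(p_l,\mathbf z),\mathbf b\big)+\partial\big(u,u_l,\mathbf b,(p_{l-1},\mathbf z)\big)\Big).
\]
Average over all choices. A given configuration arises from $O(n^4)$ cycles. Hence $-E'=\sum_\kappa\lambda_\kappa\partial\kappa$ with $0\le\lambda_\kappa=O(\delta n^{-2k-1})$, and so $\lambda_\kappa\le w(\kappa)$.

Now exchange each pair of twins with probability $\lambda_\kappa/w(\kappa)$, where $\kappa$ is its image, and do this for all $ij\in E(R)$. The closed neighbourhoods of different twins are disjoint, so the effects add up. The expectation of $J$ therefore changes by exactly $-E'$ on each pair, which gives~(U1). The new image of $H$ still lies in $\phi(H^+)$, and every vertex of $G$ keeps the type of its preimage. So~(U2) and~(U3) persist.
\end{proof}

\subsection{Approximate Packing Lemma}

The point of the next lemma is that the slack $\eta$ may be much smaller than the density $\beta$ of the unstructured graph $F$.

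\begin{lemma}[Approximate Packing Lemma]\label{lem:bulk}
Suppose $1/n\ll\eps\ll1/s\ll\eta\ll\beta\ll\theta$, and $G$ is $(\eps,s,\bd)$-typical with $\bd\ge\theta$. Let $\cH$ be $\theta$-tame with an $(\eps,\theta,T)$-pinning of load at most $\eps n$. Let $F$ be an $R$-graph that is edge-disjoint from $G$. Suppose that for all $ij\in E(R)$, every vertex of $V_i$ has $(f_{ij}\pm\eps)n$ neighbours in $V_j$ in $F$, where $0\le f_{ij}=f_{ji}\le\beta$, and that
\[
\rho_{ij}(\cH)\le d_{ij}+f_{ij}-\eta.
\]
Suppose also that either all $f_{ij}$ are zero, or $T$ is faithful and $|\cH|\ge\theta n$. Then the pinning has an extension in $G\cup F$ whose profile is $\eta n$-balanced.
\end{lemma}

\begin{proof}
Choose $1/s\ll\xi\ll\eta$ and $\beta\ll\mu\ll\theta$. Implicit constants may depend on $s$, but not on $\eps$. For each $ij$ with $f_{ij}\ge\xi$, partition $F[V_i,V_j]$ into $\lceil f_{ij}n/\mu\rceil$ matchings whose sizes differ by at most one. This is possible by Vizing's theorem and the usual balancing along alternating paths.

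We embed the graphs $H_1,H_2,\dots$ of $\cH$ in turn. The first steps are used for these pairs $ij$, one pair after another. Each such step receives a uniformly random unused matching of the pair, until only $\xi n$ of them remain. There are at most $2r^2\beta n/\mu$ such steps. With high probability, in each of them the random matching satisfies the assumptions of Lemma~\ref{lem:boost} with $\sqrt\eps$ in place of $\eps$, conditional on the past. Let $\mu_{ij}(h):=\mu$ if step $h$ receives a matching of the pair $ij$, and let $\mu_{ij}(h):=0$ otherwise.

Put $\bd(0):=\bd$ and
\[
q_{ij}(h):=\frac{\rho_{ij}(H_h)-\mu_{ij}(h)/n}{d_{ij}(h-1)}+\frac\xi n,\qquad d_{ij}(h):=(1-q_{ij}(h))\,d_{ij}(h-1).
\]
If $\mu_{ij}(h)\neq0$, then faithfulness gives $\rho_{ij}(H_h)\ge\theta/n$. So $q_{ij}(h)\ge0$. Since $\sum_h\mu_{ij}(h)/n\ge f_{ij}-\xi$, we always have $\bd(h)\ge\eta/2$. In the steps with a matching we even have $\bd(h)\ge\theta/2$.

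Let $G_0:=G$. We stop the process if $G_{h-1}$ is not $(\sqrt\eps,s,\bd(h-1))$-typical, or if the assumptions on the matching fail. Otherwise we embed $H_h$ into $G_{h-1}$. We use Lemma~\ref{lem:boost} if the step has a matching, and Lemma~\ref{lem:embed}(b) with $\delta=\xi$ if it has none. In both cases (U1)--(U3) hold. Let $U_h$ be the image of the pinned vertices of $H_h$.

To obtain $G_h$, we delete the used edges $J$. In addition, we delete each edge $e$ of $G_{h-1}[V_i,V_j]-U_h$ independently with probability $q_{ij}(h)-\pr[e\in J]$, where $\pr$ is conditional on the past. In the very unlikely event that more than $\log^2n$ additional deletions meet at one vertex, we cancel all additional deletions of this step. Thus each edge of $G_{h-1}[V_i,V_j]-U_h$ is deleted with probability $q_{ij}(h)\pm O(n^{-2})$.

Fix $i$ and a set $S$ as in the definition of typicality, and let $\nu_h:=|V_i\cap N_{G_h}(S)|$. Suppose first that $S\cap U_h=\emptyset$. By~(U2), the expected number of vertices counted by $\nu_{h-1}$ that lose two edges to $S$ is $O(1/n)$. Also by~(U2), the expected number of vertices in $U_h$ that lose an edge to $S$ is $O(\eps)$. Hence
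\[
\ex[\nu_h\mid\text{past}]=\nu_{h-1}\prod_j(1-q_{ij}(h))^{|S\cap V_j|}\pm O(\eps).
\]
In the at most $s\eps n$ steps with $S\cap U_h\ne\emptyset$, the same holds with error $O(1)$. So the sequence $\nu_h/\prod_jd_{ij}(h)^{|S\cap V_j|}$ has total drift $O(\eps n)$, and its increments are $O(\log^2n)$. By Azuma's inequality, with high probability it stays within $O(\eps n)$ of $n$ up to the stopping time. A union bound over $i$ and $S$ shows that with high probability the process does not stop early.

Finally, by~(U3) and Azuma's inequality, with high probability the profile satisfies $c_t(v)=N_t/n\pm(\xi|\cH|+2\eps n)$ for all $t$ and $v$.
\end{proof}

\subsection{Balanced packings}

\begin{lemma}\label{lem:balanced}
Suppose $1/n\ll\eps\ll1/s,1/C\ll\theta$, and $G$ is $(\eps,s,\bd)$-typical. Let $\cH$ be $\theta$-tame with $\rho(\cH)\le\bd-\theta$. Then $\cH$ has a packing into $G$ whose profile is $C$-balanced.
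\end{lemma}

\begin{proof}
Call a type $t$ \emph{small} in $H$ if $0<n_t(H)<\theta n$. We prove by induction on $k$, for all $\theta$ at once, that the lemma holds if each graph has at most $k$ small types. Choose
\[
1/s,1/C\ll1/m_0\ll\theta_{k+1}\ll\dots\ll\theta_1\ll\theta_0:=\theta.
\]
For each $H$ there is an $\ell\in\{0,\dots,k\}$ such that no $n_t(H)$ lies in $[\theta_{\ell+1}n,\theta_\ell n)$. Let $T$ be the set of types with $n_t(H)\ge\theta_\ell n$, and let $T'$ be the set of the other types that occur in $H$. Then $|T'|\le k$, and $T$ contains a type from each cluster.

Sort the graphs into at most $g:=(k+1)3^{1/\theta}$ groups according to $(\ell,T,T')$, and put $\theta':=\theta/(3g)$. Give each group $\cG$ three slices of $G$, with densities $\theta'$, $\theta'$ and $\rho(\cG)+\theta'$. It suffices to find a $C/g$-balanced packing of each group into its slices. Fix $\cG$ and let $m:=|\cG|$. If $m\le m_0$, we embed its graphs one by one using Lemma~\ref{lem:embed}, with one type for each cluster. So assume $m>m_0$.

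Let $P_H$ be the set of vertices of $H\in\cG$ whose type lies in $T'$. If $T'\ne\emptyset$, arrange the graphs $H[P_H]$ into disjoint unions with at most $n/2$ vertices each, such that all unions but the last have at least $n/4$ vertices. Fill up the clusters of each union with isolated vertices, using one type from $T$ for each cluster. In every union but the last, some type of $T'$ occurs at least $\theta n/4$ times. So these unions have at most $k-1$ small types with respect to $\theta'/4$. Their total density is at most $\theta'/2$.

We pack the unions into the first slice, the last one by Lemma~\ref{lem:embed} and the others by induction. This pins the sets $P_H$ and embeds the edges inside them. The counts for the types in $T'$ are $C'$-balanced, where $C'$ depends only on $k$ and $\theta$. We thus have a $(k\theta_{\ell+1},\theta_\ell,T)$-pinning of $\cG$ of load at most $2k\theta_{\ell+1}m$. If $T'=\emptyset$, the empty pinning has these properties. Fact~\ref{fact:round} gives a feasible $(C'/\theta+1)$-balanced profile $c$.

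Choose $\theta_{\ell+1}\ll\eta\ll\gamma\ll\theta_\ell,\theta'$. If $m\le\gamma n$, then Lemma~\ref{lem:small}, with $\gamma$ in place of $\eps$, gives an extension with profile $c$ in the second slice. Otherwise we set aside $\gamma n$ graphs of $\cG$. We extend the others in the third slice by Lemma~\ref{lem:bulk}, with $F$ empty, and obtain an $\eta n$-balanced profile $c'$. The profile $c-c'$ is feasible and $2\eta n$-balanced for the graphs set aside. Lemma~\ref{lem:small} realises it in the second slice.
\end{proof}

\section{Absorbers}

\subsection{A sparse generating set of $4$-cycles}

Every finite set $W$ carries a graph $\Gamma(W)$ whose maximum degree is bounded by an absolute constant, and in which each $S\subseteq W$ sends at least $\min\{|S|,|W\sm S|\}$ edges to its complement. This is the existence of bounded degree expanders; see~\cite{HLW}. Orient $\Gamma(W)$ arbitrarily. For an edge $e$ from $w$ to $w'$, let $\partial e:=w'-w\in\bZ^W$, and extend $\partial$ linearly. We call $g$ a \emph{circulation} if $\partial g=0$. We use two facts about flows.
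\begin{enumerate}[label=(F\arabic*)]
\item If $f\in\bZ^W$ has sum zero and $\|f\|_\infty\le k$, then $f=\partial g$ for an integer vector $g$ with $\|g\|_\infty\le k$. This follows from the max-flow min-cut theorem.
\item An integer circulation $g$ with $\|g\|_\infty\le km$ is a sum of $m$ integer circulations of norm at most $k$. Indeed, round $g/m$ to an integer circulation $g'$. Then $\|g-g'\|_\infty\le k(m-1)$, and we can use induction.
\end{enumerate}

A \emph{switch} $Q$ is a $4$-cycle in the complete $R$-graph on $V_1,\dots,V_r$ that alternates between two clusters $V_i$ and $V_j$ (possibly $i=j$), together with a labelling of its two perfect matchings as $Q^+$ and $Q^-$. Two graphs on $V(G)$ are \emph{equivalent} if each vertex has the same degree vector in both.

\begin{lemma}\label{lem:switch}
There is an absolute constant $K_0$ such that the following holds for $1/n\ll p\ll1/r$. Let $Z$ be an $R$-graph with $\Delta(Z)\le pn$. Then there is a multiset $\cQ$ of switches such that
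\begin{enumerate}[label=\rm(\roman*)]
\item every pair of vertices is an edge of at most $K_0$ switches, and every vertex lies in at most $K_0r\sqrt pn$ switches;
\item for all equivalent $L,L_0\subseteq Z$, there is $\cQ'\subseteq\cQ$ with $L-L_0=\sum_{Q\in\cQ'}(Q^+-Q^-)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat each $ij\in E(R)$ separately. Let $I$ be the set of \emph{cells} $(u,v)\in V_i\times V_j$ with $uv\in E(Z)$. We work with matrices indexed by $V_i\times V_j$, and we turn them into signed graphs by mapping $u\otimes v$ to $uv$.

On our pair, $L-L_0$ is the image of a $\{0,\pm1\}$-matrix $M$ that is supported on $I$ and has zero row and column sums. This is clear if $i\ne j$. If $i=j$, split $L-L_0$ into closed trails with alternating signs. Then record the sign of each edge in the cell whose row is the end at an even position of the trail.

Let $m:=\lceil8\sqrt pn\rceil$, and fix disjoint $m$-sets $A\subseteq V_i$ and $B\subseteq V_j$. Fix maps $h\colon V_i\to A$ and $h'\colon V_j\to B$ whose fibres have size at most $2n/m$. To each cell $z=(u,v)\in I$ we assign a pair $(a_z,b_z)\in A\times B$ with $a_z,b_z\notin\{u,v\}$, such that
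\begin{itemize}
\item distinct cells get distinct pairs;
\item cells with the same value of $h(u)$ get distinct $b_z$;
\item cells with the same value of $h'(v)$ get distinct $a_z$.
\end{itemize}
This can be done greedily, since $|I|\le m^2/64$ and at most $m/32$ cells share a value of $h(u)$ or of $h'(v)$. Let $B_u$ be the set of all $b_z$ with $z$ in row $u$, and let $A_v$ be the set of all $a_z$ with $z$ in column $v$. Consider the non-zero matrices among the following:
\begin{enumerate}[label=(\arabic*)]
\item $(u-a_z)\otimes(v-b_z)$ for $z=(u,v)\in I$;
\item $(u-h(u))\otimes\partial e$ for $u\in V_i$ and $e\in\Gamma(B_u)$;
\item $\partial e\otimes(v-h'(v))$ for $v\in V_j$ and $e\in\Gamma(A_v)$;
\item $\partial e\otimes\partial e'$ for $e\in\Gamma(A)$ and $e'\in\Gamma(B)$.
\end{enumerate}
Each of them involves four distinct vertices, so it corresponds to a switch. By the three properties of the assignment, every position is non-zero in $O(1)$ of these matrices, and every row and column is non-zero in $O(m)$ of them. Let $\cQ$ contain each of these switches six times with each labelling. Then~(i) holds. For~(ii), we show that $M$ is an integer combination of (1)--(4) with coefficients of absolute value at most $6$.

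Subtracting the matrices~(1) with coefficients $M_z$ turns $M$ into
\[
\sum_{z=(u,v)\in I}M_z\,(u\otimes b_z+a_z\otimes v-a_z\otimes b_z).
\]
For each $u$, the sum of $M_zb_z$ over the cells $z$ in row $u$ is a $\{0,\pm1\}$-vector on $B_u$ with sum zero. By~(F1), the matrices~(2), with coefficients in $\{0,\pm1\}$, allow us to replace $u$ by $h(u)$ in the first term. Likewise, the matrices~(3) replace $v$ by $h'(v)$ in the second term. We arrive at a matrix $M'$ supported on $A\times B$. It has zero row and column sums, and its entries have absolute value at most $3$.

By~(F1), row $a$ of $M'$ equals $\partial g_a$ for an integer vector $g_a$ on the edges of $\Gamma(B)$ with $\|g_a\|_\infty\le3$. The column sums of $M'$ vanish, so $\sum_ag_a$ is a circulation. By~(F2), it equals $\sum_{a\in A}g'_a$ for integer circulations $g'_a$ of norm at most $3$. Hence
\[
M'=\sum_{a\in A}a\otimes\partial(g_a-g'_a)=\sum_{e'\in\Gamma(B)}f_{e'}\otimes\partial e',\qquad\text{where }f_{e'}:=\sum_{a\in A}(g_a-g'_a)(e')\,a.
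\]
Each $f_{e'}$ has sum zero and norm at most $6$. Applying~(F1) to these vectors expresses $M'$ in terms of the matrices~(4).
\end{proof}

\subsection{Absorbing Lemma}

\begin{lemma}[Absorbing Lemma]\label{lem:absorb}
Suppose $1/n\ll\eps\ll1/s\ll p\ll\zeta\ll\gamma,\theta$, and $G$ is $(\eps,s,\bd)$-typical with $\bd\ge\theta$. Let $Z$ be an $R$-graph that is edge-disjoint from $G$, with $\Delta(Z)\le pn$, and let $L_0\subseteq Z$. Let $\cH$ be a $\theta$-tame collection of $\gamma n$ graphs with an $(\eps,\theta,T)$-pinning $\phi_0$ of load at most $\eps n$, where $T$ is faithful.

Then there are a graph $G_A\subseteq G$ with $\Delta(G_A)\le\zeta n$ and sets $P'_H\supseteq P_H$ with the following property. For every $L\subseteq Z$ equivalent to $L_0$, there is a pinning $\phi_L$ of the sets $P'_H$ that agrees with $\phi_0$ and satisfies
\begin{enumerate}[label=\rm(A\arabic*)]
\item $\phi_L$ is a $(\zeta,\theta/2,T)$-pinning of load at most $\zeta n$;
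\item $\phi_L$ maps the edges that lie inside some $P'_H$, but not inside $P_H$, bijectively onto the edges of $G_A\cup L$;
\item neither the sets $\phi_L(P'_H)$ nor the images of the vertices with a neighbour outside $P'_H$ depend on $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cQ$ and $K_0$ be as in Lemma~\ref{lem:switch}, and put $k_0:=K_0+2$. Let $k>1/\theta$ be a prime that is large in terms of $K_0$ and is chosen in terms of $\theta$ only. Choose $p\ll p_1\ll p_2\ll p_3\ll\zeta$. We apply Fact~\ref{fact:greedy} three times, with $\lambda'=p_1,p_2,p_3$, each time avoiding the edges reserved earlier.

\step{1}{Splitting into pieces with fixed degrees}
Extend the vertex set of each $Q\in\cQ$ by eight new vertices. Use them to replace each edge $e=uv$ of $Q$ by a path $P_{Q,e}$ of three reserved edges from $u$ to $v$ that alternates between the clusters of $u$ and $v$. Let $A_1$ be the union of all these paths. The four paths of $Q$ form a $12$-cycle $C_Q$.

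For each pair $e$ that is an edge of $Z$ or of some switch, let $\Theta_e$ be the union of all paths $P_{Q,e}$, together with $e$ itself if $e\in E(Z)$. These paths are internally disjoint, since no edge is reserved twice. We call the graphs $C_Q$ and $\Theta_e$ \emph{pieces}. Each piece is bipartite, with its sides in clusters $V_i$ and $V_j$ for some $ij\in E(R)$. It has bounded order and maximum degree at most $k_0$. Every vertex lies in $O(p_1n)$ pieces.

Given $L$, choose $\cQ'$ as in Lemma~\ref{lem:switch}(ii). Put $Q^L:=Q^+$ for $Q\in\cQ'$, and $Q^L:=Q^-$ otherwise. We distribute the edges of $A_1\cup L$ among the pieces as follows.
\begin{itemize}
\item If $e\in Q^L$, the two outer edges of $P_{Q,e}$ go to $C_Q$ and the middle edge goes to $\Theta_e$.
\item If $e$ is an edge of $Q$ outside $Q^L$, the middle edge goes to $C_Q$ and the outer edges go to $\Theta_e$.
\item Each $e\in L$ goes to $\Theta_e$.
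\end{itemize}
Let $K(L)$ be the spanning subgraph that a piece $K$ receives. Then $C_Q(L)$ is a perfect matching, and the inner vertices of $\Theta_e$ have degree $1$ in $\Theta_e(L)$. Suppose $e$ is an edge of $k_e$ switches. Then both ends of $e$ have degree
\[
k_e+L(e)-\sum_{Q\in\cQ}Q^L(e)=k_e+L_0(e)-\sum_{Q\in\cQ}Q^-(e)
\]
in $\Theta_e(L)$. So for every piece $K$, the degrees in $K(L)$ do not depend on $L$.

\step{2}{Splitting into perfect matchings}
Each $K(L_0)$ is an induced subgraph of a $k_0$-regular bipartite graph with $k$ vertices on each side. To see this, take a mirror copy with the sides interchanged, and join every vertex of degree less than $k_0$ to its copy. Repeat this until the graph is $k_0$-regular, and then add a disjoint $k_0$-regular bipartite graph of the right order.

Use Fact~\ref{fact:greedy} to embed the additional vertices for all pieces, and let $A_2$ consist of the additional edges. Replacing $K(L_0)$ by $K(L)$ keeps each of these graphs $k_0$-regular. By K\H onig's theorem, it then splits into $k_0$ perfect matchings.

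We have obtained a list of pairs $(S,S')$ of disjoint $k$-sets, with $k_0$ entries for each piece. The list does not depend on $L$. For every $L$ equivalent to $L_0$, the graph $A_1\cup A_2\cup L$ is the edge-disjoint union of perfect matchings, one between $S$ and $S'$ for each entry of the list.

\step{3}{A gadget for each entry}
Consider an entry with $S\subseteq V_i$ and $S'=\{a_c:c\in\bZ_k\}\subseteq V_j$. Take a type $t\in T$ in cluster $i$ whose neighbours lie in the clusters $j_1,\dots,j_\ell$, listed with multiplicity, where $j_1=j$. Note that $\ell<k$. By Fact~\ref{fact:greedy}, applied to all entries at once, we can extend $S\cup S'$ by new vertices
\[
b_{l,g}\in V_{j_g}\qquad\text{for }(l,g)\in(\bZ_k\times[\ell])\sm\{(0,1)\}.
\]

Now treat the entries in turn. For the current entry, choose distinct graphs $H_c\in\cH$ for $c\in\bZ_k$. We require that each has at most $\zeta n/2$ pinned vertices so far, and that none of these is mapped into the extended set of the entry. The load never exceeds $(\eps+kp_3)n$, so these requirements exclude far fewer than $\gamma n$ graphs.

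In each $H_c$ choose vertices $x_{c,z}$ of type $t$, for $z\in\bZ_k$, at distance at least $4$ from each other and from all pinned vertices. Let $y_{c,z,1},\dots,y_{c,z,\ell}$ be the neighbours of $x_{c,z}$, where $y_{c,z,g}$ lies in cluster $j_g$. Given a bijection $\pi\colon\bZ_k\to S$, we pin
\[
x_{c,z}\mapsto\pi(z),\qquad
y_{c,z,g}\mapsto\begin{cases}a_c&\text{if $g=1$ and $z+c=0$,}\\ b_{z+gc,\,g}&\text{otherwise.}\end{cases}
\]
This map is injective on each $H_c$. We determine the images of the edges between the newly pinned vertices.

For all $z$, $l$ and $g$, there is exactly one $c$ with $z+gc=l$. So the edges $x_{c,z}y_{c,z,g}$ cover every pair between $S$ and the vertices $b_{l,g}$ exactly once. In addition, they cover the perfect matching $\{\pi(-c)a_c:c\in\bZ_k\}$.

Every other edge has the form $y_{c,z,g}y_{c,z,g'}$. Its image is a reserved edge that avoids $S$ and does not depend on $\pi$. This image determines $g$, $g'$, $z+gc$ and $z+g'c$. As $k$ is a prime larger than $\ell$, it therefore determines $c$ and $z$. So no edge is covered twice.

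Thus the gadget covers a fixed set of reserved edges, together with a perfect matching between $S$ and $S'$ that we can choose freely through $\pi$. Let $G_A$ consist of $A_1\cup A_2$ and the fixed edges of all gadgets. Given $L$, choose each $\pi$ according to Step~2. This defines $\phi_L$ and gives~(A1) and~(A2). Only the images of the vertices $x_{c,z}$ depend on $L$. They are permuted within $S$, and all their neighbours are pinned, which gives~(A3).
\end{proof}

\section{Proof of the main results}

Both main theorems follow from the next lemma.

\begin{lemma}\label{lem:main}
Suppose $1/n\ll\eps\ll1/s\ll\theta$, and $G$ is $(\eps,s,\bd)$-typical with $\bd\ge\theta$. Let $\cH$ be $\theta$-tame with an $(\eps,\theta,T)$-pinning $\phi_0$ of load at most $\eps n$, where $T$ is faithful. Suppose $\phi_0$ maps the edges inside the sets $P_H$ to distinct edges of $G$. Suppose there is a feasible $\eps n$-balanced profile $c$ with
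\begin{equation}\label{eq:degrees}
\sum_tc_t(v)\dv(t)=\dv_G(v)\qquad\text{for all }v\in V(G).
\end{equation}
Then $G$ has a decomposition into $\cH$ that agrees with $\phi_0$.
\end{lemma}

We deduce the theorems first and prove the lemma afterwards.

\begin{proof}[Proof of Theorems~\ref{thm:linear} and~\ref{thm:exact}]
Implicit constants depend only on $\alpha$. The conditions in Theorem~\ref{thm:exact} are necessary, so assume that they hold.

For Theorem~\ref{thm:linear}, add graphs with a single edge until $e_{ij}(\cH)=e_{ij}(G)-Cn$ for all $ij\in E(R)$. Whenever two graphs have at most $n/4$ edges each, merge them so that their non-isolated vertices are disjoint. In both theorems we may therefore assume that $|\cH|=O(n)$.

\step{1}{Finding a faithful subcollection}
For each $ij\in E(R)$, there are $\Omega(n)$ graphs with $\Omega(n)$ edges in this pair. In Theorem~\ref{thm:exact}, each $\alpha$-popular vector also has $\alpha n$ graphs that witness its popularity. So we can form $\Omega(n)$ disjoint subcollections of bounded size, each with a witness for every pair and every popular vector.

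Overlay the graphs of each subcollection by independent random placements. By Markov's inequality, with probability $1-o(1)$ at most $\sqrt n$ edges coincide. We remove these coincidences one by one. To do so, we exchange one end of an offending edge with another vertex of the same graph and cluster; all but $O(1)$ choices create no new coincidence.

Suppose $H$ is a witness for a popular vector $\mathbf w$ in cluster $i$. Then for some $\mathbf a$, this cluster of $H$ has $\Omega(n)$ vertices with each of the degree vectors $\mathbf a$ and $\mathbf a+\mathbf w$. With high probability, $\Omega(n)$ vertices of either kind receive a fixed most frequent degree vector from each of the other graphs. So the overlay also has two degree vectors in cluster $i$ that differ by $\mathbf w$ and occur $\Omega(n)$ times each.

Replace each subcollection by its overlay. It suffices to pack the new collection, which we still call $\cH$. Differences of degree vectors within a cluster still lie in $\Lambda_i$, and~\eqref{eq:div} is preserved.

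Let the type of a vertex consist of its cluster index and its degree vector. Choose $\theta_0\ll\alpha$, put $K:=\lfloor1/\theta_0\rfloor+1$, and choose
\[
1/n\ll\eps\ll1/s,1/C\ll1/C'\ll\theta_K\ll\dots\ll\theta_1\ll\theta_0.
\]
Each overlay $H$ has an $\ell<K$ such that no $n_t(H)$ lies in $[\theta_{\ell+1}n,\theta_\ell n)$. By the pigeonhole principle, there is a collection $\cH^*$ of $\Omega(n)$ overlays with the same $\ell$ and the same set $T$ of types that occur at least $\theta_\ell n$ times. The set $T$ is faithful, and $\rho(\cH^*)=\Omega(1)$. In Theorem~\ref{thm:exact}, the differences of the vectors $\dv(t)$ with $t\in T$ and $i(t)=i$ generate $\Lambda_i$. For $H\in\cH^*$, let $P_H$ be the set of vertices whose type is not in $T$.

\step{2}{Packing everything else}
Let $\cH'$ consist of $\cH\sm\cH^*$ and of copies of the graphs $H[P_H]$ for $H\in\cH^*$, filled up with isolated vertices. In these copies we use a new copy of each type, and one more new type per cluster for the added vertices. Take a slice $G'$ of $G$ with densities $\rho(\cH')+\theta_K$. The complementary slice $G''$ has densities $\bd''=\Omega(1)$.

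Lemma~\ref{lem:balanced} gives a $C'$-balanced packing of $\cH'$ into $G'$. This pins the sets $P_H$ with load $O(\theta_{\ell+1}n)$. Let $G^*$ arise from $G$ by deleting the images of the graphs in $\cH\sm\cH^*$. As the packing is balanced, $G^*-G''$ has maximum degree $O(\theta_{\ell+1}n)$.

Choose $\theta_{\ell+1}\ll1/s^*\ll\theta^*\ll\theta_\ell$. Then $G^*$ is $(\theta_{\ell+1}^{1/2},s^*,\bd'')$-typical, with room to spare. We aim to apply Lemma~\ref{lem:main} to $G^*$ and $\cH^*$ with the parameters $\theta_{\ell+1}^{1/2},s^*,\theta^*$. Fact~\ref{fact:round} provides a feasible $O(C')$-balanced profile $c$. Only~\eqref{eq:degrees} remains to be arranged.

\step{3}{Correcting the degrees}
Let $\mathbf f(v):=\dv_{G^*}(v)-\sum_tc_t(v)\dv(t)$. For $ij\in E(R)$ and $v\in V_i$, we have
\[
f_j(v)=|N_G(v)\cap V_j|-n\rho_{ij}(\cH)\pm O(C'),\qquad \sum_{v\in V_i}f_j(v)=n^2\big(\rho_{ij}(G)-\rho_{ij}(\cH)\big).
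\]

In Theorem~\ref{thm:linear}, this gives $1\le f_j(v)\le3C$. The sum equals $Cn$ if $i\ne j$, and $2Cn$ if $i=j$. By Fact~\ref{fact:factor}, $G''$ has a subgraph with degree vectors $\mathbf f(v)$. After deleting it from $G^*$, we have~\eqref{eq:degrees}.

In Theorem~\ref{thm:exact}, we have $\|\mathbf f(v)\|_\infty\le3\eps n$ and $\sum_{v\in V_i}\mathbf f(v)=0$. All degree vectors that occur in cluster $i$ of $\cH^*$ are congruent modulo $\Lambda_i$. Since $\sum_tc_t(v)=|\cH^*|$, condition~\eqref{eq:div} shows that $\mathbf f(v)\in\Lambda_i$. Consider the integer vectors $(z_t)$ with sum zero, indexed by the types $t\in T$ with $i(t)=i$. The map $(z_t)\mapsto\sum_tz_t\dv(t)$ sends them onto $\Lambda_i$. As $\Lambda_i$ is free, this map has a linear right inverse $\tau_i$. There are only $O(1)$ possibilities for the map, so we may take $\tau_i$ of norm $O(1)$. Add $\tau_i(\mathbf f(v))$ to the values of $c$ at $v$, for all $i$ and all $v\in V_i$. The new profile is feasible and $O(\eps n)$-balanced, and it satisfies~\eqref{eq:degrees}.

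In both cases, Lemma~\ref{lem:main} completes the packing.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Choose
\[
\eps\ll\eps'\ll1/s\ll\eta\ll\gamma_3\ll p\ll\zeta\ll\gamma_1\ll\beta\ll\theta.
\]
By~\eqref{eq:degrees} we have $\rho(\cH)=\rho(G)=\bd\pm\eps$, and so $|\cH|\ge\theta^2n/2$. Partition $\cH$ into $\cH_1,\cH_2,\cH_3$ with $|\cH_1|=\gamma_1n$ and $|\cH_3|=\gamma_3n$. Faithfulness gives $\theta\gamma_a\le\rho(\cH_a)\le\gamma_a/\theta$ for $a\in\{1,3\}$.

Let $G_0$ be the image of the edges inside the sets $P_H$, so $\Delta(G_0)\le\eps n/\theta$. Split $G-G_0$ into slices $Z,G_1,G_2$ with densities $p$, $\beta$ and $\bd-p-\beta$. Let $L_0$ be a slice of $Z$ with densities $p-\rho(\cH_3)+2\eta$. All four graphs are typical with parameters $\eps'$ and $s$.

\step{1}{Embedding the absorber}
Apply Lemma~\ref{lem:absorb} to $G_1$, $Z$, $L_0$ and $\cH_1$, with $2rp,\gamma_1,\beta$ in place of $p,\gamma,\theta$. We obtain $G_A\subseteq G_1$ and the pinnings $\phi_L$. By Fact~\ref{fact:round}, there is an $\eps'n$-balanced profile $c^1$ for $\cH_1$ that is feasible for $\phi_{L_0}$. Lemma~\ref{lem:small}, with $\gamma_1$ and $\beta$ in place of $\eps$ and $\theta$, gives an extension of $\phi_{L_0}$ in $G_1-G_A$ with profile $c^1$.

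Let $F$ be the graph of unused edges of $G_1$. Apart from edges of $G_0$, the graphs in $\cH_1$ cover exactly $G_1-F$ and $L_0$. Since $c^1$ is balanced, every vertex of $V_i$ has $(f_{ij}\pm\sqrt{\eps'})n$ neighbours in $V_j$ in $F$, where
\[
f_{ij}:=\beta+p-\rho_{ij}(\cH_1)-\rho_{ij}(\cH_3)+2\eta\in[0,\beta].
\]

\step{2}{Packing most of the graphs}
We have $(d_{ij}-p-\beta)+f_{ij}=\rho_{ij}(\cH_2)+2\eta\pm\eps$. So Lemma~\ref{lem:bulk}, with $\sqrt{\eps'}$ and $\theta^2/4$ in place of $\eps$ and $\theta$, extends the pinning of $\cH_2$ in $G_2\cup F$. The resulting profile $c^2$ is $\eta n$-balanced. Hence the graph $F'$ of unused edges of $G_2\cup F$ satisfies $\Delta(F')\le\sqrt\eta n$.

\step{3}{Covering the leftover}
Treat the edges $uv$ of $F'$ in turn. Choose a graph $H\in\cH_3$ that has at most $\eta^{1/3}n$ pinned vertices so far, none of which is mapped to $u$ or $v$. This excludes at most $2r\eta^{1/6}n<\gamma_3n$ graphs. As $T$ is faithful, $H$ has an edge between the right clusters at distance at least $2$ from all pinned vertices. Pin this edge onto $uv$.

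We obtain a $(2\eta^{1/3},\theta/2,T)$-pinning of $\cH_3$ of load at most $2\sqrt\eta n$. The profile $c-c^1-c^2$ is feasible for it and $2\eta n$-balanced. Lemma~\ref{lem:small}, with $\gamma_3$ and $p$ in place of $\eps$ and $\theta$, gives an extension in $Z$ with this profile. In this step the edges of $L_0$ may be used a second time. Let $L$ consist of the edges of $Z$ that this extension does not use.

\step{4}{Absorbing}
Every graph in $\cH$ now has a placement, and the images sum to
\[
G_0+(G_1-F+L_0)+(G_2+F-F')+(F'+Z-L)=G+L_0-L.
\]
The placements have profile $c$. By~\eqref{eq:degrees}, this sum therefore has the same degree vectors as $G$. So $L$ is equivalent to $L_0$.

In the placements of $\cH_1$, replace $\phi_{L_0}$ by $\phi_L$. By~(A3), they remain placements and no edge outside the sets $P'_H$ moves. By~(A2), the sum of the images changes by $L-L_0$. It now equals $G$, so we have a decomposition.
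\end{proof}

\section{Applications}

In this section $R$ is a single loop, and we add isolated vertices to graphs that have fewer than $n$ vertices.

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Discard the edgeless graphs, so that $|\cH|\le n$. We have $\Lambda_1=\{0\}$. Since $G$ is regular and $\sum_He(H)=e(G)$, the degrees of the graphs in $\cH$ sum to the degree of $G$. This is~\eqref{eq:div}, so Theorem~\ref{thm:exact} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
Part~(i) is a special case of Theorem~\ref{thm:linear}. The conditions in~(ii) are clearly necessary, so assume that they hold. Let $|H|$ be the number of non-isolated vertices of $H$. By taking disjoint unions, we may assume that $|H|>n/2$ for all but at most one graph. Then $|\cH|\le2n+1$.

Choose $1/n\ll\zeta\ll1/s\ll1/k$, and call $H$ \emph{short} if $|H|\le(1-\zeta)n$. If more than $\zeta n+1$ graphs are short, then $\Lambda_1=k\bZ$ and $k$ is $\zeta$-popular. In this case Theorem~\ref{thm:exact} applies.

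Otherwise, identify $V(K_n)$ with $\bZ_n$. List the graphs with the short ones first, and assign to them consecutive cyclic intervals of lengths $|H|$. Since $\sum_H|H|=n(n-1)/k$, every vertex lies in exactly $(n-1)/k$ intervals. Embed the short graphs edge-disjointly, each onto its own interval. The graph with $|H|\le n/2$, if there is one, goes first. The others are embedded one by one using Lemma~\ref{lem:embed}, with the interval as the only cluster. The graph $G$ of unused edges is $(\sqrt\zeta,s,1)$-typical.

For each remaining graph, pin its isolated vertices onto the complement of its interval. The intervals of these graphs are consecutive. So they define a feasible $1$-balanced profile for the two types `degree $k$' and `degree $0$', and the load is at most $3\zeta n$. This profile satisfies~\eqref{eq:degrees}. Lemma~\ref{lem:main}, with $T$ consisting of the type `degree $k$', completes the decomposition.
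\end{proof}

\end{document}
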